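\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsthm,amsmath,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Remark}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\Eb}{\bar{\mathbb{E}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\size}{size}

\begin{document}

\title[Spin glass dynamics: Gaussian fluctuations]{Spin glass dynamics: Gaussian fluctuations at all temperatures}
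\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{60F05, 60K35, 82C44}
\keywords{spin glasses, Glauber dynamics, dynamical mean field theory, central limit theorem, heterogeneous interaction, universality, Stein's method}

\begin{abstract}
We prove a central limit theorem for the Glauber dynamics of the Sherrington--Kirkpatrick model and of mixed $p$-spin Ising spin glasses. At every positive temperature and over every finite time horizon, the empirical measure of the spin trajectories has Gaussian fluctuations around the solution of the dynamical mean field equations. The covariance is explicit, and the rate of convergence is the optimal $n^{-1/2}$. The law of the couplings enters the limit only through a shift proportional to its third moment. A quenched version separates the thermal fluctuations from those due to the disorder.
\end{abstract}

\maketitle
\tableofcontents

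\section{Introduction}

This work concerns the fluctuations of single-site dynamics in mean field Ising spin glasses. There are $n$ spins $\sigma_i\in\{-1,1\}$, and each set $e$ of at least two and at most $p_*$ sites carries an independent centered coupling $J_e$, with variance of order $n^{1-|e|}$. Whenever its clock rings, spin $i$ is resampled according to the local field
\begin{equation}\label{eq:system-n}
h_i(t)=\sum_{e\ni i}J_e\prod_{j\in e\setminus i}\sigma_j(t).
\end{equation}
The main example is the Glauber dynamics of the Sherrington--Kirkpatrick (SK) model. There $p_*=2$, the clocks are Poisson processes, and the new spin equals $x$ with probability proportional to $e^{\beta xh_i(t)}$. Dynamical mean field theory describes a typical spin, for large $n$, by a single non-Markovian particle driven by the field
\begin{equation}\label{eq:system}
h(t)=G(t)+\int_{[0,t)}\nu'(Q(t,s))\,\sigma(s)\,R(t,ds).
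\end{equation}
Here $\nu$ is a polynomial determined by the variances of the couplings, $Q$ and $R$ are the correlation and response of the particle itself, and $G$ is a centered Gaussian process with covariance $\nu(Q(t,s))$.

Equations of this type originate in the physics literature \cite{SZ,Sommers,CK}; see \cite{Szamel} for a recent cavity derivation for Glauber dynamics. For Langevin dynamics they were established in \cite{BAG95,BAG97,Guionnet,BADG}. Universality and other ensembles of couplings are treated in \cite{DLZ,CCM,FMWW}, and a rigorous cavity method for first-order algorithms is given in \cite{DGPZ2}. Arnese and Hu \cite{AH} obtained rates of convergence for Langevin dynamics with asymmetric couplings. For Ising spins, Grunwald \cite{Grunwald} proved large deviation estimates for the Glauber dynamics of the Gaussian SK model. Dandi, Gamarnik, Pernice and Zdeborov\'a \cite{DGPZ} derived limiting equations for a block approximation of its systematic scan. These results concern the limit and the distance to it. They do not identify the law of the fluctuations.

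For weakly interacting particles, whose couplings have size $1/n$, the central limit theorem is classical \cite{Sznitman,ShigaTanaka}, and it has recently been extended to non-exchangeable systems \cite{SY}. For the Gibbs measure of the SK model it is known at high temperature \cite{GT,Talagrand,CC}. For glassy dynamics, the fluctuations are a central object of the physical theory. The four-point susceptibility
\[
n\Var\Big(\frac1n\sum_{i=1}^n\sigma_i(t)\sigma_i(s)\Big)
\]
is the standard measure of dynamical heterogeneity \cite{FP,BB}, and its splitting according to the source of randomness is discussed in \cite{FPRR}. We know of no earlier proof, for the Glauber dynamics of these models, that this quantity converges or that the fluctuations are Gaussian.

We prove both statements. Theorem \ref{thm:clt} is a central limit theorem for all bounded measurable functions of the trajectory. It gives the mean and covariance explicitly, together with the optimal rate in Wasserstein distance. Theorem \ref{thm:quenched} is the corresponding result for fixed couplings, and Corollary \ref{cor:chi} identifies the susceptibility. The temperature and the time horizon are arbitrary, and the couplings need only four moments.

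Our concentration step resembles the scheme that Bayraktar and Wu \cite{BW} used to obtain concentration for graphon particle systems. They compare the particles with independent heterogeneous processes and control the comparison, by a Gronwall argument, in terms of one error sum for each row of the random interaction matrix. These sums are small because they are conditionally centered and sub-Gaussian. Two obstacles arise for spin glasses. The row sums in \eqref{eq:system-n} have order one. Moreover, a synchronous coupling does not close, since a fraction $a$ of disagreeing spins changes the fields by about $\sqrt a$.

We therefore compare likelihoods in place of trajectories, along a family of heterogeneous systems in which each coupling is partly replaced by its mean field effect. Centered row sums then reappear. Each is either a conditionally sub-Gaussian martingale or an empirical average at an earlier time. This gives concentration at scale $n^{-1/2}$, uniformly over the family (Proposition \ref{prop:conc}). With this uniformity we can expand one order further and obtain an approximate Stein identity (Proposition \ref{prop:stein}). Causality makes that identity solvable at every temperature (Lemma \ref{lem:series}).

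Several ingredients are borrowed. Interpolating at one site is Talagrand's form of the cavity method \cite{Talagrand}, which is also the route to the static limit theorems cited above. Our operators $\cD_{i,t}$ are a rigorous version of the response fields of \cite{MSR}, and the series for the covariance corresponds to the ladder sums of \cite{BB}. Non-Gaussian couplings are handled by the cumulant expansion used in \cite{KKP}.

\subsection{Organization}
Section \ref{sec:model} gives the assumptions, the limiting particle and the main results. Section \ref{sec:pf} contains the proofs, with the concentration estimate in Section \ref{sec:conc} and the second order expansion in Section \ref{sec:expansion}. Statements that involve only the limiting particle are proved in Appendix \ref{sec:app}.

\subsection{Notation}
We write $[n]=\{1,\dots,n\}$, $\sigma_A=\prod_{j\in A}\sigma_j$ and $e\setminus i=e\setminus\{i\}$. The $L^q$ norm is $\|\cdot\|_q$, the Wasserstein-1 distance is $W_1$, and $\one$ is the constant function one. The letter $C$ and the symbol $O(\cdot)$ refer to constants that may change from line to line. They may depend on the data in the standing assumptions, but never on $n$.

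\section{Model, assumptions, results}\label{sec:model}

Fix $T\in(0,\infty)$, an integer $p_*\ge2$ and weights $w_2,\dots,w_{p_*}\ge0$. Let $\nu(x)=\sum_pw_px^{p-1}$ and $n\ge2p_*$. An \emph{edge} is a set $e\subset[n]$ with $2\le|e|\le p_*$ and $w_{|e|}>0$. We set
\[
S_e=w_{|e|}\binom{n-1}{|e|-1}^{-1},\qquad J_e=\sqrt{S_e}\,\xi_e .
\]
The SK model is the case $p_*=2$, $w_2=1$.

\medskip
\noindent\textbf{Standing Assumptions:}
\begin{itemize}
\item The $\xi_e$ are i.i.d.\ with mean $0$, variance $1$ and finite fourth moment. We write $\gamma=\E\xi_e^3$.
\item The update rule $\ell_t(x,h)$ is Borel and smooth in $h$, and $\sum_{x=\pm1}e^{\ell_t(x,h)}=1$. For each $k\ge1$, $\partial_h^k\ell$ is bounded.
\item The clocks $\tau_i$ are i.i.d.\ finite subsets of $(0,T]$. Let $K_i$ be the cardinality of $\tau_i$. For every $c>0$ there is $C(c)$ such that, for all Borel $\phi\ge0$,
\begin{equation}\label{eq:clock}
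\E\Big[e^{cK_i}\sum_{t\in\tau_i}\phi(t)\Big]\le C(c)\int_0^T\phi(t)\,dt .
\end{equation}
\item A finite set $\mathsf T\subset[0,T]$ of starting times is given, with $0\in\mathsf T$. The starting values $\zeta_i\in\{-1,1\}^{\mathsf T}$ are i.i.d. The couplings, clocks and starting values are independent.
\end{itemize}

The paths $\sigma_i$ are right continuous and piecewise constant. At $t\in\mathsf T$ we set $\sigma_i(t)=\zeta_i(t)$. At $t\in\tau_i$ we set $\sigma_i(t)=x$ with conditional probability $e^{\ell_t(x,h_i(t))}$, where $h_i$ is given by \eqref{eq:system-n}. By \eqref{eq:clock}, the clocks are a.s.\ disjoint from each other and from $\mathsf T$, and $K_i$ has all exponential moments. We write $K_A=\sum_{i\in A}K_i$.

\begin{Remark}
Glauber dynamics corresponds to $\mathsf T=\{0\}$, Poisson clocks, and
\[
\ell_t(x,h)=\beta x(h+h_{\rm ext})-\log\big(2\cosh(\beta(h+h_{\rm ext}))\big),\qquad \beta\in(0,\infty).
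\]
A bounded time-dependent $\beta$ gives simulated annealing. The clocks $\tau_i=(\upsilon_i+\{0,1,2,\dots\})\cap(0,T]$, with $\upsilon_i$ uniform on $(0,1)$, give the systematic scan in a fixed random order. Further starting times will be used to run several copies of the dynamics with the same couplings.
\end{Remark}

Let $Q$ be a Borel positive semidefinite kernel on $[0,T]^2$ with $Q(t,t)=1$. Let $R(t,\cdot)$ be a signed measure on $[0,t)$, Borel in $t$, with bounded total variation. The particle driven by $(Q,R)$ has a clock $\tau$ and starting values as above, and it is updated with the field \eqref{eq:system}. Given $\tau$, the vector $(G(t))_{t\in\tau}$ is centered Gaussian with covariance $\nu(Q(t,s))$ and independent of the starting values. For $t\in\tau$ put $\eta(t)=\partial_h\ell_t(\sigma(t),h(t))$.

\begin{Proposition}\label{prop:wp}
There is exactly one pair $(Q,R)$ whose particle satisfies
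\begin{equation}\label{eq:fixed}
Q(t,s)=\E[\sigma(t)\sigma(s)],\qquad R(t,B)=\E\Big[\sigma(t)\sum_{s\in\tau\cap B}\eta(s)\Big]
\end{equation}
for all $s,t\in[0,T]$ and all Borel $B\subset[0,t)$.
\end{Proposition}

We call this particle the \emph{limiting particle}, and $\Eb$ denotes expectation for independent copies of it.

The covariance is expressed through some differential operators. For each site $i$, regard the path $\sigma_i$ and the finitely many fields $(h_i(t))_{t\in\tau_i}$ as separate variables, and define
\[
\cD_{i,t}=\frac{\partial}{\partial h_i(t)}+\eta_i(t),\qquad \eta_i(t)=\partial_h\ell_t(\sigma_i(t),h_i(t)),\qquad t\in\tau_i .
\]
An \emph{operator} on a finite set $B$ of sites is a polynomial in the $\cD_{i,t}$, $i\in B$, whose coefficients are Borel functions of $(\tau_i,\sigma_i)_{i\in B}$. Its \emph{size} is the sum of the absolute values of its coefficients. Operators commute. For an operator $O$ of bounded degree, $O\one$ and each of its derivatives in the fields is bounded by $C\size(O)$. Also,
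\begin{equation}\label{eq:factor}
(OO')\one=(O\one)(O'\one)\quad\text{if $O$ and $O'$ differentiate at disjoint sets of sites.}
\end{equation}

For $A\subset B$, the partial average $\lan O\ran_A$ is the following operator on $B\setminus A$. Write $O$ as a polynomial in the $\cD_{j,t}$ with $j\notin A$. Apply each coefficient to $\one$, and integrate over independent limiting particles at the sites of $A$, keeping the other clocks and paths fixed. By \eqref{eq:factor} and Fubini's theorem, partial averages can be taken in any order. The full average is the number $\lan O\ran=\Eb[O\one]$, and $O$ is \emph{centered} if $\lan O\ran=0$.

Let $\fA$ be the Banach space of one-site operators of degree at most $3$ with $\|u\|:=\sup\size(u)/(1+K)^3<\infty$. The copy of $u\in\fA$ at site $i$ is $u_i$. For two sites $0$ and $1$, put $\delta_1(t,s)=\sigma_1(t)\sigma_1(s)-Q(t,s)$. Writing $Q$ for $Q(t,s)$, define
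\begin{align}
\cZ_{01}(t)&=\sum_{s\in\tau_0,\,s<t}\nu'(Q)\,\delta_1(t,s)\,\cD_{0,s}+\sum_{s\in\tau_1,\,s<t}\nu'(Q)\,\sigma_1(t)\sigma_0(s)\,\cD_{1,s}\notag\\
&\qquad+\int_{[0,t)}\big[\nu''(Q)\,\delta_1(t,s)-\nu'(Q)\big]\sigma_0(s)\,R(t,ds),\label{eq:Z}\\
\cB_{01}&=\sum_{t\in\tau_0}\cD_{0,t}\cZ_{01}(t)+\sum_{t\in\tau_1}\cD_{1,t}\cZ_{10}(t),\qquad \cT u=\lan u_0\cB_{01}\ran_0 .\notag
\end{align}
Then $\cT$ is a bounded linear map on $\fA$. For a set $e$ of sites we also put
\[
\cA_e=\sum_{i\in e}\sum_{t\in\tau_i}\sigma_{e\setminus i}(t)\,\cD_{i,t}.
\]

For bounded Borel functions $f,g$ of $(\tau,\sigma)$, let $\tilde g=g-\Eb g$ and
\begin{gather}
\Psi_n(g)=\frac1{\sqrt n}\sum_{i=1}^n\tilde g(\tau_i,\sigma_i),\notag\\
\Sigma(f,g)=\sum_{k\ge0}\big\lan\tilde f\,\cT^k\tilde g\big\ran,\qquad
b(g)=\frac{\gamma\,w_2^{3/2}}{6}\sum_{k\ge0}\big\lan(\cT^k\tilde g)_0\,\cA_{\{0,1\}}^3\big\ran.\label{eq:Sigma}
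\end{gather}
Our first result is stated under the joint law of the couplings and the dynamics.

\begin{Theorem}\label{thm:clt}
The series \eqref{eq:Sigma} converge absolutely, and $\Sigma$ is symmetric.
\begin{enumerate}[(i)]
\item For bounded Borel $g_1,\dots,g_m$, the vector $(\Psi_n(g_a))_{a\le m}$ converges in law, and with all its moments, to the Gaussian vector with means $b(g_a)$ and covariances $\Sigma(g_a,g_{a'})$.
\item If $g$ is not a.s.\ constant for the limiting particle, then $\Sigma(g,g)>0$ and
\[
W_1\big(\mathrm{Law}(\Psi_n(g)),\,\mathcal N(b(g),\Sigma(g,g))\big)\le\frac{C(g)}{\sqrt n}.
\]
\end{enumerate}
\end{Theorem}

\begin{Remark}
The rate in (ii) is optimal. If $g$ takes the values $\pm1$, then $\Psi_n(g)$ lies on a lattice of mesh $2/\sqrt n$, and the Gaussian limit is at mean distance of order $n^{-1/2}$ from that lattice.
\end{Remark}

\begin{Remark}
The covariance does not depend on the law of $\xi_e$. The shift $b$ vanishes if $\gamma=0$ or $w_2=0$. It also vanishes if $\ell_t(-x,-h)=\ell_t(x,h)$ and the law of $\zeta_i$ is symmetric. In that case $(\sigma_1,h_1)\mapsto(-\sigma_1,-h_1)$ preserves the law of the limiting particle and changes the sign of $\cA_{\{0,1\}}$.
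\end{Remark}

To fix the couplings, consider $k$ copies of the dynamics that are independent given $J=(J_e)$. Run the $a$-th copy in the time interval $[(a-1)(T+1),(a-1)(T+1)+T]$, with its own clocks and starting values. This produces a single system that satisfies the standing assumptions. Let $g^a$ be $g$ evaluated on the $a$-th copy, and let $\Sigma^{(2)}$ be the form \eqref{eq:Sigma} for $k=2$. Put
\[
\Sigma_{\rm dis}(g)=\Sigma^{(2)}(g^1,g^2),\qquad\Sigma_{\rm th}(g)=\Sigma(g,g)-\Sigma_{\rm dis}(g).
\]

\begin{Theorem}\label{thm:quenched}
Let $g$ be bounded and Borel, and let $m_n=\E[\Psi_n(g)\,|\,J]$.
\begin{enumerate}[(i)]
\item $m_n$ converges in law to $\mathcal N(b(g),\Sigma_{\rm dis}(g))$.
\item The conditional law of $\Psi_n(g)-m_n$ given $J$ converges weakly, in probability, to $\mathcal N(0,\Sigma_{\rm th}(g))$. Moreover, $\Var(\Psi_n(g)\,|\,J)\to\Sigma_{\rm th}(g)$ in $L^2$.
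\item If $g$ is not a.s.\ constant for the limiting particle, then $\Sigma_{\rm th}(g)>0$.
\end{enumerate}
\end{Theorem}

The choice $g=\sigma(t)\sigma(s)$ gives the four-point susceptibility.

\begin{Corollary}\label{cor:chi}
Consider Glauber dynamics at any $\beta<\infty$, and fix $0\le s<t\le T$. Let $Q_n=\frac1n\sum_i\sigma_i(t)\sigma_i(s)$ and $g=\sigma(t)\sigma(s)$. Then $\sqrt n(Q_n-Q(t,s))$ is asymptotically $\mathcal N(b(g),\Sigma(g,g))$, and
\[
n\Var(Q_n)\to\Sigma(g,g)\in(0,\infty),\qquad n\Var(Q_n\,|\,J)\to\Sigma_{\rm th}(g)\in(0,\infty)\ \text{ in }L^2 .
\]
\end{Corollary}

\begin{proof}
All updates have positive probability, so $g$ takes both values with positive probability. Apply Theorems \ref{thm:clt} and \ref{thm:quenched}.
\end{proof}

\begin{Remark}
All constants depend on $T$ and on the bounds for $\ell$. We make no claim about time horizons that grow with $n$, or about zero temperature.
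\end{Remark}

\section{Proofs}\label{sec:pf}

Section \ref{sec:property} states the facts we need about the limiting particle. Section \ref{sec:interp} connects the spin glass to independent particles, and Section \ref{sec:conc} proves concentration along that connection. Section \ref{sec:expansion} derives the Stein identity, from which the theorems follow in Section \ref{sec:complete}. We repeatedly use the bounds
\begin{equation}\label{eq:S}
S_e\le Cn^{1-|e|},\qquad\sum_{e\ni i}S_e\le C,\qquad\sum_{e\ni i,j}S_e\le \frac Cn\quad(i\ne j).
\end{equation}

\subsection{Properties of the limiting system}\label{sec:property}

For $i\in e$ and $|e|=p$, let
\begin{align*}
\rho_{p,i}(t)&=(p-1)\int_{[0,t)}Q(t,s)^{p-2}\sigma_i(s)\,R(t,ds),\\
\cG_{e,i}&=\frac12\sum_{s,t\in\tau_i}Q(t,s)^{p-1}\cD_{i,t}\cD_{i,s}+\sum_{t\in\tau_i}\rho_{p,i}(t)\cD_{i,t},\qquad
\cV_e=\frac12\cA_e^2-\sum_{i\in e}\cG_{e,i}.
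\end{align*}
The terms $\cD_{i,t}^2$ in $\cV_e$ cancel, because $Q(t,t)=1$. Sorting the other terms by their later time gives
\begin{align}
\cV_e&=\sum_{i\in e}\sum_{t\in\tau_i}\cD_{i,t}\,\cY_{e,i}(t),\label{eq:V}\\
\cY_{e,i}(t)&=\sum_{j\in e}\ \sum_{s\in\tau_j,\,s<t}\big[\sigma_{e\setminus i}(t)\sigma_{e\setminus j}(s)-1_{\{j=i\}}Q(t,s)^{p-1}\big]\cD_{j,s}-\rho_{p,i}(t).\notag
\end{align}
Since $\sigma_{e\setminus i}$ does not jump at $t\in\tau_i$, the operator $\cY_{e,i}(t)$ involves only spins and fields strictly before $t$.

Let $t\in\tau_i$, and let $F$ be a function of the clocks and of the spins and fields strictly before $t$. Then $\cD_{i,t}^kF=F\cdot(e^{-\ell_t}\partial_h^ke^{\ell_t})(\sigma_i(t),h_i(t))$. For $k\ge1$ we have $\sum_x\partial_h^ke^{\ell_t(x,h)}=0$. Hence, in every system considered below,
\begin{equation}\label{eq:causal}
\E\big[\cD_{i,t}^kF\,\big|\,\text{clocks, couplings, Gaussian variables, spins before }t\big]=0,\qquad k\ge1.
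\end{equation}

The next two lemmas are proved in Appendix \ref{sec:app}.

\begin{Lemma}\label{lem:center}
For $i\in e$ and $t\in\tau_i$ we have $\lan\cY_{e,i}(t)\ran_{e\setminus i}=0$ and $\lan\cV_e\ran_{e\setminus i}=0$. Moreover,
\begin{equation}\label{eq:BV}
\cB_{01}=\sum_p(p-1)\,w_p\,\lan\cV_{\{0,\dots,p-1\}}\ran_{\{2,\dots,p-1\}},
\end{equation}
and $\cT u$ is centered for every $u\in\fA$.
\end{Lemma}

\begin{Lemma}\label{lem:series}
If $g$ is a bounded Borel function of $(\tau,\sigma)$, then $\|\cT^kg\|\le\|g\|_\infty C^k/k!$ for all $k\ge0$.
\end{Lemma}

\subsection{Interpolation with independent particles}\label{sec:interp}

A \emph{hybrid system} is specified by a number $\theta_e\in[0,1]$ for each edge and by a set $\Lambda\subset[n]$ of \emph{pinned} sites. The pinned sites have deterministic finite clocks, disjoint from each other and from $\mathsf T$. The other clocks are random as before. The field \eqref{eq:system-n} is replaced by
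\[
h_i(t)=\sum_{e\ni i}J_e^\theta\,\sigma_{e\setminus i}(t)+\sum_p\Big(\sqrt{\lambda_{p,i}}\,G_{p,i}(t)+\lambda_{p,i}\,\rho_{p,i}(t)\Big),\qquad\lambda_{p,i}=\sum_{e\ni i,\,|e|=p}(1-\theta_e)S_e .
\]
Here $J_e^\theta=\sqrt{\theta_e}J_e$, except that for $e\subset\Lambda$ we also allow $J^\theta_e$ to be an arbitrary constant. Given the clocks, the vectors $(G_{p,i}(t))_{t\in\tau_i}$ are centered Gaussian with covariance $Q(t,s)^{p-1}$, and independent of each other and of the couplings and starting values. The \emph{weight} of the system is
\[
\kappa=1+\sum_{j\in\Lambda}(1+K_j).
\]
Every site satisfies $\|1+K_j\|_m\le C(m)\kappa$ for all $m<\infty$.

The original system has $\theta\equiv1$ and $\Lambda=\emptyset$. Suppose that $A\cap\Lambda=\emptyset$ and that $\theta_e=0$ for all edges meeting $A$. Then the sites of $A$ are independent limiting particles, and they are independent of the other sites.

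Once an edge $e$ is fixed, $\E^x$ denotes expectation in the system where $J_e^\theta$ is replaced by the constant $x$ and nothing else is changed.

\begin{Lemma}\label{lem:diff}
Let $F$ be a function of the clocks, paths and fields, smooth in the fields. Assume that $F$ and its derivatives up to order three (up to order four for \eqref{eq:diff2}) are bounded by a polynomial in $K_{[n]}$. Let $e\not\subset\Lambda$ and $\theta_e\in(0,1)$. Then
\begin{align}
\big|\partial_{\theta_e}\E F-S_e\E[\cV_eF]\big|&\le CS_e^{3/2}\sup_x\big|\E^x[\cA_e^3F]\big|,\label{eq:diff1}\\
\Big|\partial_{\theta_e}\E F-S_e\E[\cV_eF]-\frac{\gamma\sqrt{\theta_e}}{4}S_e^{3/2}\E[\cA_e^3F]\Big|&\le CS_e^{2}\sup_x\big|\E^x[\cA_e^4F]\big|.\label{eq:diff2}
\end{align}
\end{Lemma}

\begin{proof}
Given the clocks, only finitely many families $\sigma$ of paths are possible. Given also the couplings and the Gaussian vectors, the probability of $\sigma$ is $\pi(\sigma)e^{\mathcal L}$. Here $\pi(\sigma)$ is the probability of its starting values, and
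\[
\mathcal L=\sum_i\sum_{t\in\tau_i}\ell_t(\sigma_i(t),h_i(t)).
\]
Thus $\E F=\E\sum_\sigma\pi(\sigma)Fe^{\mathcal L}$. For fixed $\sigma$, the parameters enter only through the fields, and
\[
\partial_{h_i(t)}(Fe^{\mathcal L})=e^{\mathcal L}\cD_{i,t}F .
\]
Since $\sum_\sigma\pi(\sigma)e^{\mathcal L}=1$ for all values of the parameters, the growth assumption justifies differentiation under the expectation.

By Gaussian integration by parts, the derivative of $\E F$ in $\lambda_{|e|,i}$ is $\E[\cG_{e,i}F]$. The dependence on $\theta_e$ through these parameters therefore contributes $-S_e\sum_{i\in e}\E[\cG_{e,i}F]$.

Next, $f(x)=\E^xF$ satisfies $f^{(k)}(x)=\E^x[\cA_e^kF]$. The dependence on $\theta_e$ through $J_e^\theta$ contributes $\E[J_e\phi(J_e)]/(2\sqrt{\theta_e})$, where $\phi(y)=f'(\sqrt{\theta_e}\,y)$. Taylor expansion at $0$ gives
\begin{align*}
\E[J_e\phi(J_e)]&=S_e\E\phi'(J_e)+O\big(\E|J_e|^3\|\phi''\|_\infty\big),\\
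\E[J_e\phi(J_e)]&=S_e\E\phi'(J_e)+\tfrac12\E[J_e^3]\,\E\phi''(J_e)+O\big(\E[J_e^4]\|\phi'''\|_\infty\big).
\end{align*}
Adding the two contributions proves both bounds.
\end{proof}

\subsection{Concentration estimates}\label{sec:conc}

Let $A\subset[n]$ with $1\le|A|\le p_*$. An \emph{observable on $A$ with horizon $t$} is a Borel function $\psi_A$ of the clocks of the sites in $A$ and of their paths and fields on $[0,t]$. We require it to be smooth in the fields, with
\[
|\partial^\alpha\psi_A|\le(1+K_A)^3,\qquad0\le|\alpha|\le3 .
\]
An \emph{average with horizon $t$} is a sum
\[
\Delta=\sum_An^{-|A|}\tilde\psi_A,\qquad\tilde\psi_A=\psi_A-\Eb\psi_A,
\]
with one such observable, possibly zero, for each $A$. The weights $n^{-|A|}$ sum to at most $C$. Those of the sets containing a given site sum to at most $C/n$.

\begin{Proposition}\label{prop:conc}
For every even $q\ge2$ there is $C(q)$ such that
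\[
\|\Delta\|_q\le C(q)\,\kappa^4n^{-1/2}
\]
for every average $\Delta$ and every hybrid system of weight $\kappa$.
\end{Proposition}

\begin{proof}
Fix $n$ and $q$. Constants in this proof may depend on $q$. Put $\varepsilon=\kappa^4n^{-1/2}$. Let $M(t)$ be the maximum of $1$ and the supremum of $\|\Delta\|_q/\varepsilon$ over all hybrid systems and all averages with horizon $t$. The function $M$ is nondecreasing. It is finite because $\|\Delta\|_q\le C\kappa^3$.

Conditioning on the clocks in a set $B$ with $|B|\le p_*$ gives, a.s., a hybrid system with pinned set $\Lambda\cup B$. Its weight is at most $C\kappa(1+K_{B\setminus\Lambda})$. Hence, for averages with horizon $t$,
\begin{equation}\label{eq:pin}
\E\big[|\Delta|^q\,\big|\,(\tau_j)_{j\in B}\big]^{1/q}\le C(1+K_{B\setminus\Lambda})^4M(t)\,\varepsilon .
\end{equation}
With $B=e$, the same argument applies under $\E^x$. Therefore $\|\Delta\|_q\le CM(t)\varepsilon$ under $\E^x$, uniformly in $e$ and $x$.

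Now fix a hybrid system and an average $\Delta$ with horizon $t_0$. Write $M=M(t_0)$ and $\Gamma=\varepsilon^qM^{q-1}$. We will show that
\begin{equation}\label{eq:goal}
\E\Delta^q\le C\,\Gamma\Big(1+\int_0^{t_0}M(t)\,dt\Big).
\end{equation}
Taking the supremum then gives $M(t_0)\le C(1+\int_0^{t_0}M(t)\,dt)$, and Gronwall's inequality completes the proof.

\textbf{Step 1 (Reduction to one term)} We have $\E\Delta^q=\sum_An^{-|A|}\E[\tilde\psi_A\Delta^{q-1}]$. The sets that meet $\Lambda$ have total weight at most $C\kappa/n$. By H\"older's inequality they contribute at most $C\kappa^4n^{-1}(M\varepsilon)^{q-1}\le C\Gamma$.

Fix $A$ disjoint from $\Lambda$. Let $\Delta'$ be the average obtained from $\Delta$ by deleting the terms that meet $A$. Since $\|\Delta-\Delta'\|_{2q}\le C\kappa^3/n$,
\[
\big|\E[\tilde\psi_A(\Delta^{q-1}-(\Delta')^{q-1})]\big|\le C\kappa^3n^{-1}(M\varepsilon)^{q-2}\le C\Gamma .
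\]
It remains to bound $\E F$, where $F=\tilde\psi_A(\Delta')^{q-1}$, by the right side of \eqref{eq:goal}.

\textbf{Step 2 (Interpolation)} For $r\in[0,1]$, let $\E_r$ refer to the system in which $\theta_e$ is replaced by $r\theta_e$ for every edge meeting $A$. This is a hybrid system of the same weight, and $\E_0F=0$. The function $\E_rF$ is continuous on $[0,1]$, so it suffices to bound its derivative on $(0,1)$.

Let $O$ be an operator on an edge $e$, of degree at most $3$ and size at most $C(1+K_e)^3$. The derivatives of $\Delta'$ of orders one to three in the fields of $e$ are bounded by
\[
W=\sum_{B\cap e\ne\emptyset}n^{-|B|}(1+K_B)^3,\qquad\text{where }\ \|W\|_m\le C(m)\kappa^3/n\le C(m)\varepsilon .
\]
By the Leibniz rule,
\[
\big|OF-(\Delta')^{q-1}O\tilde\psi_A\big|\le C(1+K_e)^3(1+K_A)^3\sum_{a=1}^{\min(3,q-1)}W^a|\Delta'|^{q-1-a}.
\]
H\"older's inequality now gives
\begin{equation}\label{eq:leibniz}
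\E_r\big|OF-(\Delta')^{q-1}O\tilde\psi_A\big|\le C\kappa^6n^{-1}(M\varepsilon)^{q-2}\le C\Gamma,\qquad\E_r|OF|\le C\kappa^3(M\varepsilon)^{q-1}.
\end{equation}
These bounds also hold under $\E_r^x$.

Apply \eqref{eq:diff1} to the edges that meet $A$. By \eqref{eq:S}, $\sum_eS_e^{3/2}\le Cn^{-1/2}$ over these edges, so the remainders sum to at most $C\Gamma$. The edges with at least two sites in $A$ have $\sum_eS_e\le C/n$, so they also contribute at most $C\Gamma$. For the remaining edges, the terms of \eqref{eq:V} with $t>t_0$ have zero mean by \eqref{eq:causal}. Using the first bound in \eqref{eq:leibniz} for the other terms, we obtain
\[
\Big|\frac d{dr}\E_rF\Big|\le C\Gamma+\sum_{i\in A}\E_r\big[|\Delta'|^{q-1}(|I_i|+|I_i'|)\big],
\]
where
\begin{align*}
I_i&=\sum_{t\in\tau_i,\,t\le t_0}\cD_{i,t}\sum_{e\cap A=\{i\}}\theta_eS_e\,\cY_{e,i}(t)\,\tilde\psi_A,\\
I_i'&=\sum_{e\cap A=\{i\}}\theta_eS_e\sum_{j\in e\setminus i}\ \sum_{t\in\tau_j,\,t\le t_0}\cD_{j,t}\,\cY_{e,j}(t)\,\tilde\psi_A .
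\end{align*}
In these expressions each $\cD_{j,s}$ with $j\notin A$ acts as multiplication by $\eta_j(s)$. Indeed, $\tilde\psi_A$ does not depend on $h_j$, and no update occurs twice in a term.

\textbf{Step 3 (Row sums at earlier times)} Fix $t\in\tau_i$. The inner sum in $I_i$ is a linear combination of $\tilde\psi_A$ and of the $\cD_{i,s}\tilde\psi_A$ with $s\in\tau_i$, $s<t$. The coefficients are the row sums
\begin{gather*}
\sum_{e}\theta_eS_e\Big(\sum_{j\in e\setminus i}\sum_{s\in\tau_j,\,s<t}\sigma_{e\setminus i}(t)\sigma_{e\setminus j}(s)\eta_j(s)-\rho_{|e|,i}(t)\Big),\\
\sum_{e}\theta_eS_e\big(\sigma_{e\setminus i}(t)\sigma_{e\setminus i}(s)-Q(t,s)^{|e|-1}\big).
\end{gather*}
Condition on the clocks in $A$. There are then at most $C2^{K_i}$ possible paths $\sigma_i$. If $\sigma_i$ is replaced by a fixed one of them, each row sum is a bounded multiple of an average with horizon $t$, by Lemma \ref{lem:center} and \eqref{eq:S}. Sum \eqref{eq:pin} over the possible paths and apply H\"older's inequality conditionally. This gives
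\[
\E_r\big[|\Delta'|^{q-1}|I_i|\big]\le C\,\Gamma\,\E\Big[e^{CK_A}\sum_{t\in\tau_i,\,t\le t_0}M(t)\Big]\le C\,\Gamma\int_0^{t_0}M(t)\,dt,
\]
where the last step uses \eqref{eq:clock} and the independence of the clocks.

\textbf{Step 4 (Conditionally centered row sums)} We can write
\[
I_i'=N\tilde\psi_A+\sum_{s\in\tau_i}N_s\,\cD_{i,s}\tilde\psi_A .
\]
Each of $N$ and $N_s$ has the form $\sum_{j\notin A}\sum_{t\in\tau_j}\eta_j(t)y_j(t)$. Here $y_j(t)$ is determined by the clocks and by the spins and fields before $t$, and
\[
|y_j(t)|\le c_j:=C\sum_{e\ni i,j}S_e(1+K_e).
\]
Condition on the clocks, couplings and Gaussian variables, and list the updates in chronological order. By \eqref{eq:causal}, $N$ and $N_s$ are then sums of martingale differences. By the Azuma--Hoeffding inequality they are conditionally sub-Gaussian, with variance proxy at most
\[
C\sum_{j\ne i}K_jc_j^2\le\frac Cn\sum_{e\ni i}S_e(1+K_e)^3 .
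\]
The last bound follows from the Cauchy--Schwarz inequality and \eqref{eq:S}. Hence $\|I_i'\|_q\le C\kappa^{3/2}n^{-1/2}\le C\varepsilon$, and $\E_r[|\Delta'|^{q-1}|I_i'|]\le C\Gamma$. This proves \eqref{eq:goal}.
\end{proof}

\subsection{Expansion at one site}\label{sec:expansion}

In this section $\E_r$ refers to the hybrid system with $\Lambda=\emptyset$, with $\theta_e=r$ for $e\ni1$, and with $\theta_e=1$ otherwise. Thus $\E_1=\E$ is the original system. For an operator $O$ we write $[O]_r=\E_r[O\one]$ and $[O]=[O]_1$.

A \emph{row} is an operator
\[
\bX=\sum_{e\ni1,\ 2\le|e|\le p_*}n^{1-|e|}X_e,
\]
where $X_e$ is an operator on $e$ of degree at most $3$ and size at most $C(1+K_e)^3$, and $\lan X_e\ran_{e\setminus1}=0$. The letter $v$ denotes an operator on site $1$ of degree at most $C$ and size at most $C(1+K_1)^C$. The constants below depend on $\bX$ and $v$ only through these bounds. Note that $\lan v\bX\ran_1$ is again a row.

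\begin{Lemma}\label{lem:rows}
For rows $\bX,\bX'$ and $r\in[0,1]$,
\[
\E_r|v\bX\one|\le Cn^{-1/2},\qquad\E_r|v\bX\bX'\one|\le Cn^{-1}.
\]
\end{Lemma}

\begin{proof}
Write $\bX=\sum_\alpha\bX_\alpha\cD_1^\alpha$. Here $\cD_1^\alpha$ runs over the at most $(1+K_1)^3$ monomials of degree at most $3$ at site $1$, and $\bX_\alpha$ differentiates only at the other sites. Put $\Delta_\alpha=\bX_\alpha\one$. If $\tau_1$ and $\sigma_1$ are fixed, then $\Delta_\alpha$ is $C(1+K_1)^3$ times an average. Apply Proposition \ref{prop:conc} with site $1$ pinned, and sum over $\alpha$ and over the possible paths $\sigma_1$. This gives
\[
\E_r\big[\max_\alpha\Delta_\alpha^2\,\big|\,\tau_1\big]\le Ce^{CK_1}/n .
\]
By \eqref{eq:factor}, $v\bX\one=\sum_\alpha\Delta_\alpha\,(v\cD_1^\alpha\one)$, and the first bound follows.

Similarly, $v\bX\bX'\one=\sum_{\alpha,\alpha'}(\bX_\alpha\bX'_{\alpha'}\one)(v\cD_1^\alpha\cD_1^{\alpha'}\one)$. By \eqref{eq:factor}, the difference $\bX_\alpha\bX'_{\alpha'}\one-\Delta_\alpha\Delta'_{\alpha'}$ involves only pairs of sets $e,e'$ that share a site other than $1$. These pairs have total weight $O(1/n)$, and each of their terms is bounded by a polynomial in $K_{e\cup e'}$. The Cauchy--Schwarz inequality now gives the second bound.
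\end{proof}

By Lemma \ref{lem:center}, $\mathbf V=\sum_{e\ni1}S_e\cV_e$ is a row. We also decompose
\[
\sqrt n\sum_{e\ni1}S_e^{3/2}\cA_e^3=\mathsf a+\mathbf A,\qquad\mathsf a=\sqrt n\sum_{e\ni1}S_e^{3/2}\lan\cA_e^3\ran_{e\setminus1}.
\]
Then $\mathbf A$ is a row and $\mathsf a\in\fA$. By \eqref{eq:S}, edges of size at least three contribute $O(n^{-1/2})$ to $\mathsf a$. Therefore
\begin{equation}\label{eq:a}
\big\|\mathsf a-w_2^{3/2}\lan\cA_{\{1,2\}}^3\ran_2\big\|\le Cn^{-1/2}.
\end{equation}
Let $\Phi$ be a function of the clocks and paths of the sites $2,\dots,n$, with $|\Phi|\le1$. Take $O=v\Phi$ or $O=v\bX\Phi$, and apply \eqref{eq:diff2} to $F=O\one$. Since $\sum_{e\ni1}S_e^2\le C/n$, we get
\begin{equation}\label{eq:dr}
\frac d{dr}[O]_r=[\mathbf VO]_r+\frac{\gamma\sqrt r}{4\sqrt n}\,[(\mathsf a+\mathbf A)O]_r+O(n^{-1}).
\end{equation}

\begin{Lemma}\label{lem:decouple}
Uniformly in $r\in[0,1]$,
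\[
[v\Phi]_r=\lan v\ran\,\E\Phi+O(n^{-1/2}),\qquad[v\bX\Phi]_r=[\lan v\bX\ran_1\Phi]+O(n^{-1}).
\]
\end{Lemma}

\begin{proof}
By \eqref{eq:dr} and Lemma \ref{lem:rows}, the derivative in $r$ of $[v\Phi]_r$ is $O(n^{-1/2})$, and that of $[v\bX\Phi]_r$ is $O(n^{-1})$. At $r=0$, site $1$ is a limiting particle independent of the other sites. Hence $[v\Phi]_0=\lan v\ran[\Phi]_0$ and $[v\bX\Phi]_0=[\lan v\bX\ran_1\Phi]_0$. The same derivative bounds, applied to $\Phi$ and to $\lan v\bX\ran_1\Phi$, take us back from $r=0$ to $r=1$.
\end{proof}

For the rest of this section, fix $g$ with $|g|\le1$. Fix also a function $\varphi$ such that $|\varphi|\le1$, $|\varphi'|\le1$, and $\varphi'$ is $1$-Lipschitz. Put
\[
\Psi=\Psi_n(g),\qquad\Psi'=\Psi-n^{-1/2}\tilde g_1,\qquad\Phi=\varphi(\Psi').
\]
Since $|\varphi(\Psi)-\Phi|\le2n^{-1/2}$, Lemma \ref{lem:rows} shows that every row satisfies
\begin{equation}\label{eq:swap}
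[\bX\Phi]=[\bX\varphi(\Psi)]+O(n^{-1}).
\end{equation}
The following lemma linearizes operators on several sites. For the SK model only the trivial case $k=1$ is needed.

\begin{Lemma}\label{lem:linear}
Let $1\le k\le p_*$. Let $U$ be a centered operator on $[k]$, symmetric in the sites, of degree at most $3$ and size at most $C(1+K_{[k]})^3$. Put $U^\flat=\lan U\ran_{\{2,\dots,k\}}$. Then
\[
[U\varphi(\Psi)]=k\,[U^\flat\varphi(\Psi)]+O(n^{-1}).
\]
\end{Lemma}

\begin{proof}
Let $k\ge2$ and $X=U-U^\flat$. The mean $\bX$ of the copies of $X$ on the $k$-sets containing $1$ is a row. By exchangeability, $[X\varphi(\Psi)]=[\bX\varphi(\Psi)]$. By \eqref{eq:swap} and Lemma \ref{lem:decouple}, this equals $[\lan\bX\ran_1\varphi(\Psi)]+O(n^{-1})$. Since $\lan U^\flat\ran=0$, we have $\lan X\ran_1=\lan U\ran_1$. Using exchangeability again,
\[
[U\varphi(\Psi)]=[U^\flat\varphi(\Psi)]+[\lan U\ran_1\varphi(\Psi)]+O(n^{-1}).
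\]
The operator $\lan U\ran_1$ is centered and symmetric on $k-1$ sites, and its average over all sites but one is a copy of $U^\flat$. The claim follows by induction on $k$.
\end{proof}

For centered $u\in\fA$, define
\[
L(u)=\frac1{\sqrt n}\sum_{i=1}^n[u_i\varphi(\Psi)]=\sqrt n\,[u_1\varphi(\Psi)].
\]

\begin{Proposition}\label{prop:stein}
For every centered $u\in\fA$,
\[
L(u)-L(\cT u)=\lan u\tilde g\ran\,\E\varphi'(\Psi)+\frac{\gamma w_2^{3/2}}6\lan u_0\cA_{\{0,1\}}^3\ran\,\E\varphi(\Psi)+O\big(\|u\|n^{-1/2}\big).
\]
\end{Proposition}

\begin{proof}
By linearity we may assume $\|u\|\le1$. Taylor's formula gives
\[
\varphi(\Psi)=\Phi+n^{-1/2}\tilde g_1\varphi'(\Psi')+O(n^{-1}).
\]
Apply the first part of Lemma \ref{lem:decouple} with $v=u_1\tilde g_1$ and with $\varphi'(\Psi')$ in place of $\Phi$. Since $|\varphi'(\Psi')-\varphi'(\Psi)|\le2n^{-1/2}$, we find
\begin{equation}\label{eq:st1}
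L(u)=\sqrt n\,[u_1\Phi]+\lan u\tilde g\ran\,\E\varphi'(\Psi)+O(n^{-1/2}).
\end{equation}
As $u$ is centered, $[u_1\Phi]_0=0$. We therefore compute $[u_1\Phi]$ by integrating \eqref{eq:dr} with $O=u_1\Phi$.

For the first term of \eqref{eq:dr}, use Lemma \ref{lem:decouple}, \eqref{eq:swap} and exchangeability. Uniformly in $r$,
\[
[u_1\mathbf V\Phi]_r=\sum_pw_p\,[U^{(p)}\varphi(\Psi)]+O(n^{-1}),\qquad U^{(p)}=\lan u_0\cV_{\{0,\dots,p-1\}}\ran_0 .
\]
Each $U^{(p)}$ is a symmetric operator on $p-1$ sites, and it is centered by Lemma \ref{lem:center}. By \eqref{eq:BV}, $\sum_p(p-1)w_p(U^{(p)})^\flat=\cT u$. Lemma \ref{lem:linear} thus gives
\begin{equation}\label{eq:st2}
[u_1\mathbf V\Phi]_r=n^{-1/2}L(\cT u)+O(n^{-1}).
\end{equation}
For the second term of \eqref{eq:dr}, Lemmas \ref{lem:rows} and \ref{lem:decouple} and the bound \eqref{eq:a} give
\begin{equation}\label{eq:st3}
[u_1(\mathsf a+\mathbf A)\Phi]_r=w_2^{3/2}\lan u_0\cA_{\{0,1\}}^3\ran\,\E\varphi(\Psi)+O(n^{-1/2}).
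\end{equation}
Finally, $\int_0^1\frac{\sqrt r}4\,dr=\frac16$. Inserting \eqref{eq:st2} and \eqref{eq:st3} into \eqref{eq:dr}, and the result into \eqref{eq:st1}, proves the proposition.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:clt} and \ref{thm:quenched}}\label{sec:complete}

\begin{proof}[Proof of Theorem \ref{thm:clt}]
The series converge absolutely by Lemma \ref{lem:series}. We have
\[
\lan\tilde f\,\cT^k\tilde g\ran=\lan\tilde g_0\,\cB_{01}\cB_{12}\cdots\cB_{k-1,k}\,\tilde f_k\ran .
\]
Since $\cB_{01}=\cB_{10}$, the form $\Sigma$ is symmetric.

By scaling, assume $|g|\le1$, and write $b=b(g)$ and $\Sigma=\Sigma(g,g)$. By Lemmas \ref{lem:center} and \ref{lem:series}, $u=\sum_{k\ge0}\cT^k\tilde g$ is a centered element of $\fA$ with $u-\cT u=\tilde g$. Since $L(\tilde g)=\E[\Psi\varphi(\Psi)]$, Proposition \ref{prop:stein} yields
\begin{equation}\label{eq:stein}
\big|\E[(\Psi-b)\varphi(\Psi)-\Sigma\,\varphi'(\Psi)]\big|\le\frac C{\sqrt n}\big(\|\varphi\|_\infty+\|\varphi'\|_\infty+\|\varphi''\|_\infty\big).
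\end{equation}

(i) Take $\varphi(x)=\cos\lambda x$ and $\varphi(x)=\sin\lambda x$. The characteristic function $\phi_n$ of $\Psi$ then satisfies
\[
\phi_n'(\lambda)=(\mathrm ib-\Sigma\lambda)\phi_n(\lambda)+O\big((1+\lambda^2)n^{-1/2}\big),\qquad\phi_n(0)=1 .
\]
Hence $\phi_n(\lambda)\to\exp(\mathrm ib\lambda-\Sigma\lambda^2/2)$, and in particular $\Sigma\ge0$. The Cram\'er--Wold device gives joint convergence. By Proposition \ref{prop:conc}, $\Psi_n(g)$ is bounded in every $L^q$, so all moments converge as well.

(ii) Suppose that $\Sigma=0$, so that $\Psi\to b$ in probability. Apply Proposition \ref{prop:stein} with $u=\tilde g$ and $\varphi(x)=\sin(x-b)$. The right side tends to $\Eb\tilde g^2$. On the left side, $n^{-1/2}\sum_i(\tilde g-\cT\tilde g)_i\one$ is bounded in $L^2$ by Proposition \ref{prop:conc}, while $\|\varphi(\Psi)\|_2\to0$. So the left side tends to $0$, and $g$ is a.s.\ constant.

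Now let $\Sigma>0$, and let $Z$ have law $\mathcal N(b,\Sigma)$. For every $1$-Lipschitz $f$, the Stein equation
\[
\Sigma\varphi'(x)-(x-b)\varphi(x)=f(x)-\E f(Z)
\]
has a solution with $\|\varphi\|_\infty+\|\varphi'\|_\infty+\|\varphi''\|_\infty\le C(\Sigma)$. This is \cite[Lemma 2.4]{CGS} after an affine change of variable. The bound on $W_1$ follows from \eqref{eq:stein} and Kantorovich duality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quenched}]
Consider the system formed by $k$ copies. Apply Proposition \ref{prop:conc} to this system and to the original one. The empirical mean of $g^a$ converges both to $\Eb g^a$ and to $\Eb g$, so these numbers agree. Therefore $\Psi^a:=\Psi_n(g^a)$, $a\le k$, are conditionally i.i.d.\ copies of $\Psi_n(g)$ given $J$. By Theorem \ref{thm:clt} they converge jointly, with all moments, to a Gaussian vector. Its means are $b(g)$, its variances are $\Sigma(g,g)$, and its other covariances are $\Sigma_{\rm dis}(g)$.

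Uniformly in $n$, we have $\|m_n-k^{-1}\sum_{a\le k}\Psi^a\|_2\le C(g)k^{-1/2}$. Letting $n\to\infty$ and then $k\to\infty$ shows that $(\Psi^1-m_n,\Psi^2-m_n,m_n)$ has a Gaussian limit, and that its first two moments converge. The three coordinates are uncorrelated. Their means tend to $0$, $0$ and $b(g)$, and their variances tend to $\Sigma_{\rm th}$, $\Sigma_{\rm th}$ and $\Sigma_{\rm dis}$. This proves (i).

For (ii), let $\chi_n(\lambda)=\E[e^{\mathrm i\lambda(\Psi^1-m_n)}\,|\,J]$. Then
\[
\E\chi_n(\lambda)\to e^{-\lambda^2\Sigma_{\rm th}/2},\qquad\E|\chi_n(\lambda)|^2=\E e^{\mathrm i\lambda(\Psi^1-\Psi^2)}\to e^{-\lambda^2\Sigma_{\rm th}}.
\]
So $\chi_n(\lambda)\to e^{-\lambda^2\Sigma_{\rm th}/2}$ in $L^2$ for each $\lambda$, which gives weak convergence in probability. In the same way, $V_n=\Var(\Psi^1\,|\,J)$ satisfies
\[
\E V_n=\tfrac12\E(\Psi^1-\Psi^2)^2\to\Sigma_{\rm th},\qquad\E V_n^2=\tfrac14\E\big[(\Psi^1-\Psi^2)^2(\Psi^3-\Psi^4)^2\big]\to\Sigma_{\rm th}^2 .
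\]

For (iii), note that $2\Sigma_{\rm th}=\Sigma^{(2)}(g^1-g^2,g^1-g^2)$. If this vanishes, Theorem \ref{thm:clt}(ii) gives $g^1=g^2$ a.s.\ for the limiting particle of the two-copy system. All update probabilities are positive. Hence, for one copy and for two, the limiting law of $(\tau,\sigma)$ is equivalent to the law under which each update is a fair coin toss. Under that law the two copies are i.i.d., so $g$ is a.s.\ constant.
\end{proof}

\appendix

\section{Proofs of results on the limiting system}\label{sec:app}

\begin{proof}[Proof of Proposition \ref{prop:wp}]
The right sides of \eqref{eq:fixed} define a map $\mathcal F$ on pairs $(Q,R)$. Its values satisfy $\|R(t,\cdot)\|_{\rm TV}\le\|\partial_h\ell\|_\infty\E K$, so we restrict to pairs with this bound. For two such pairs $z=(Q,R)$ and $\hat z=(\hat Q,\hat R)$, let
\[
d_t(z,\hat z)=\sup_{s\le t'\le t}\big(|Q-\hat Q|(t',s)+\|R(t',\cdot)-\hat R(t',\cdot)\|_{\rm TV}\big).
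\]
The set of pairs is complete for $d_T$.

Let $\rho$ and $\hat\rho$ be the integral terms in \eqref{eq:system} for the two pairs. Let $G$ and $\hat G$ be their Gaussian terms, taken independent given $\tau$. Let $\E_r$ refer to the particle with field
\[
\sqrt{1-r}\,G+\sqrt r\,\hat G+(1-r)\rho+r\hat\rho .
\]
For a one-site observable $\psi$ with horizon $t_0$, the computation in the proof of Lemma \ref{lem:diff} gives
\[
\frac d{dr}\E_r\psi=\E_r\Big[\frac12\sum_{s,t\in\tau}\big(\nu(\hat Q)-\nu(Q)\big)(t,s)\,\cD_t\cD_s\psi+\sum_{t\in\tau}(\hat\rho-\rho)(t)\,\cD_t\psi\Big].
\]
Terms involving a time after $t_0$ vanish by \eqref{eq:causal}. By \eqref{eq:clock}, the rest is bounded by
\[
C\,\E\Big[(1+K)^4\sum_{t\in\tau,\,t\le t_0}d_t(z,\hat z)\Big]\le C\int_0^{t_0}d_t(z,\hat z)\,dt .
\]
Apply this to $\sigma(t_0)\sigma(s)$ for $s\le t_0$, and to a fixed multiple of $\sigma(t_0)\sum_{s\in\tau,\,s<t_0}\phi(s)\eta(s)$ for Borel $|\phi|\le1$. We obtain
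\[
d_{t_0}(\mathcal Fz,\mathcal F\hat z)\le C\int_0^{t_0}d_t(z,\hat z)\,dt .
\]
So some iterate of $\mathcal F$ is a contraction, and $\mathcal F$ has a unique fixed point.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:center}]
Let $e=\{0,\dots,p-1\}$ and $t\in\tau_0$, and write $Q$ for $Q(t,s)$. By \eqref{eq:fixed} and independence,
\begin{align*}
\lan\cY_{e,0}(t)\ran_{\{2,\dots,p-1\}}&=\sum_{s\in\tau_0,\,s<t}Q^{p-2}\delta_1(t,s)\cD_{0,s}+\sum_{s\in\tau_1,\,s<t}Q^{p-2}\sigma_1(t)\sigma_0(s)\cD_{1,s}\\
&\quad+\int_{[0,t)}\big[(p-2)Q^{p-3}\delta_1(t,s)-Q^{p-2}\big]\sigma_0(s)\,R(t,ds),
\end{align*}
where the term with the factor $p-2$ is absent for $p=2$. Now average over site $1$. The terms containing $\delta_1$ vanish. By \eqref{eq:fixed}, the second sum becomes $\int Q^{p-2}\sigma_0(s)R(t,ds)$, which cancels the remaining integral. Hence $\lan\cY_{e,0}(t)\ran_{e\setminus0}=0$.

By \eqref{eq:causal}, $\lan\sum_{t\in\tau_j}\cD_{j,t}\cY_{e,j}(t)\ran_j=0$ for every $j\in e$. Together with \eqref{eq:V}, this gives $\lan\cV_e\ran_{e\setminus0}=0$. It also shows that only the terms $i=0$ and $i=1$ of \eqref{eq:V} survive in $\lan\cV_e\ran_{\{2,\dots,p-1\}}$. Multiplying the display above by $(p-1)w_p$ and summing over $p$ gives \eqref{eq:Z}, which proves \eqref{eq:BV}. Finally, $\lan\cT u\ran=\lan u_0\lan\cB_{01}\ran_1\ran=0$.
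\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:series}]
Let $k\ge1$ and $|g|\le1$. We have
\[
\cT^kg=\lan g_0\,\cB_{01}\cdots\cB_{k-1,k}\ran_{\{0,\dots,k-1\}},
\]
with the clock and path of site $k$ held fixed. The $k+1$ clocks are a.s.\ disjoint, and we condition on them. Expand each factor $\cB_{a-1,a}$, which we call \emph{link} $a$, according to its definition. A term of the expansion selects for link $a$ a \emph{head} $i\in\{a-1,a\}$ and a time $t_a\in\tau_i$. The corresponding factor is $\cD_{i,t_a}\cZ_{ij}(t_a)$, where $j$ is the other end of the link.

Let $1\le a\le k-1$ and $t^*=\max(t_a,t_{a+1})$. Only links $a$ and $a+1$ involve site $a$. Suppose that $t^*\in\tau_a$. Then site $a$ enters the term through $\cD_{a,t^*}$ or $\cD_{a,t^*}^2$, multiplied by an operator that involves this site only before $t^*$. By \eqref{eq:causal}, the average over site $a$ vanishes. So in a nonzero term, whenever an inner site is the head of one of its links, its other link has a strictly later time and a different head.

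It follows that each nonzero term has an index $c\in\{0,\dots,k\}$ with the following properties. The links $a\le c$ have head $a-1$, the links $a>c$ have head $a$, and
\[
t_1>t_2>\dots>t_c,\qquad t_{c+1}<t_{c+2}<\dots<t_k .
\]
In particular, the heads are distinct sites.

The size of $\cZ_{ij}(t)$ is at most $C(1+K_i)(1+K_j)$, and at most four derivatives act at each site. After the operators at the sites $0,\dots,k-1$ are applied to $\one$, each term is therefore an operator on site $k$ of size at most $C^k(1+K_k)\prod_{a<k}(1+K_a)^2$. If $c<k$, the sum over $t_k\in\tau_k$ costs a factor $K_k$. The other times belong to distinct independent clocks, so \eqref{eq:clock} turns their sums into integrals over ordered times. Hence
\[
\size(\cT^kg)\le C^k(1+K_k)^2\Big(\frac{T^k}{k!}+\sum_{c=0}^{k-1}\frac{T^{k-1}}{c!\,(k-1-c)!}\Big)\le(1+K_k)^2\,\frac{C^k}{k!},
\]
with a larger $C$ in the last expression.
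\end{proof}

\end{document}
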